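# The Blaschke Condition on Weakly Pseudoconvex Domains

Claude

*Autonomous unpublished manuscript*

## Introduction

We prove two results on the zeros of functions in the Nevanlinna class. The Henkin–Skoda characterization of these zeros is false for pseudoconvex domains of finite type (Chapter 3). It is true up to a power of a logarithm for every bounded pseudoconvex domain with $C^2$ boundary (Chapters 1 and 2).

Let $\Omega\subset\mathbb C^n$ be a bounded domain with $C^2$ boundary, and let $\delta$ be the distance from $\partial\Omega$. The Nevanlinna class $N(\Omega)$ consists of the holomorphic functions $h$ such that $\log^+|h|$ has a harmonic majorant. Equivalently, $\log^+|h|$ has bounded integrals over the surfaces $\{\delta=\varepsilon\}$. For an effective divisor $Z$ and $A\ge0$ we put
$$\mathcal B_A(Z):=\int_Z\delta\,\log^A(e+1/\delta)\,d\mathcal H^{2n-2},$$
counting multiplicities. By Green's formula, the divisor of a non-zero element of $N(\Omega)$ satisfies the *Blaschke condition* $\mathcal B_0(Z)<\infty$.

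Henkin [He] and Skoda [S] proved the converse for strictly pseudoconvex domains, when there is no topological obstruction. Their theorem was extended to complex ellipsoids by Bonami and Charpentier [BoC], and to pseudoconvex domains of finite type in $\mathbb C^2$ by Chang, Nagel and Stein [CNS]. Convex domains of finite type were treated by Bruna, Charpentier and Dupain [BCD], Cumenge [Cu], and Diederich and Mazzilli [DM], and lineally convex ones by Charpentier, Dupain and Mounkaila [CDM]. To our knowledge, the case of a general pseudoconvex domain of finite type has remained open. Du [Du] recently showed that sup-norm estimates for $\bar\partial$ can fail on such domains, by an obstruction different from the one found here.

Our negative answer (Theorem 3.1) concerns the domains
$$\Omega_n:=\{|z_1|^8+|z_2|^8+|z_1z_2^2|^2+|z_3|^2+\dots+|z_n|^2<1\}\qquad(n\ge3).$$
Each contains an explicit hypersurface $Z$ that is not the divisor of a Nevanlinna function, although
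$$\mathcal B_A(Z)<\infty\qquad\forall A<1 .$$
Moreover, $Z$ is part of the divisor of a Nevanlinna function. Hence no condition inherited by subdivisors can characterize the zero sets of $N(\Omega_n)$. We also give a smooth counterexample in $\mathbb C^2$, so finite type cannot be dropped from the theorem of [CNS].

Our positive result (Theorem 2.1) holds on every bounded pseudoconvex domain with $C^2$ boundary, with no assumption on the type. A principal divisor $Z$ is the divisor of a Nevanlinna function as soon as
$$\mathcal B_A(Z)<\infty\qquad\text{for some }A>3 .$$
The best exponent valid for all such domains therefore lies between $1$ and $3$. We do not determine it.

The method starts from the thesis of Dall'Ara [D]. Extending one-variable work of Berndtsson and of Christ [Ch], he identifies the weighted Kohn Laplacian with a magnetic Schrödinger operator with a matrix potential, and he deduces decay of Bergman kernels from coercivity by Agmon's method. To use these ideas for an $L^1$ problem we must deal with two obstacles.

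1. As [D] points out, for $n\ge2$ the potential has a negative part, which is the trace of the curvature. We replace the Euclidean metric by a Kähler–Einstein metric, for which this trace is constant.
2. Agmon decay may be slower than the growth of volume. We apply the Agmon estimate repeatedly, each time to an extremal holomorphic function measured in its own weight.

The counterexample also has its origin in [D]. The first three terms defining $\Omega_n$ form one of the model weights studied there, and the obstruction lives in the thin hyperbolic regions along the coordinate axes. Chapter 3 can be read independently of the rest.

## Notation

We write $d\mathcal L$ for Lebesgue measure, $\nabla$ and $\Delta$ for the Euclidean gradient and Laplacian, and $x\cdot y$ for the real scalar product. The complex Hessian of $\varphi$ is $H_\varphi$, and "psh" means plurisubharmonic. Psh functions are not identically $-\infty$. We put $\ell(t):=\log(e+1/t)$ and note that $s\le Ct$ implies $s\ell(s)^A\le C'\,t\ell(t)^A$. The symbols $\lesssim$ and $\approx$ denote inequalities up to multiplicative constants.

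# Chapter 1. The Kohn Laplacian of a Kähler–Einstein metric

This chapter provides the $L^1$ estimate for $\bar\partial$ used in Chapter 2. Section 1.1 collects the results we quote. Section 1.2 uses the Schrödinger operator to regularize the datum at unit scale. Sections 1.3 through 1.5 construct the weights that handle large scales, and Section 1.6 combines the two. Implicit constants depend only on $n$.

## 1.1 Kähler–Einstein potentials

**Definition 1.1.** Let $U\subset\mathbb C^n$ be a bounded pseudoconvex domain and $\varphi$ a smooth psh function on $U$. A *Kähler–Einstein potential* for $(U,\varphi)$ is a smooth strictly psh function $\psi$ such that the metric $g=H_\psi$ is complete and
$$\det g=e^{\psi-\varphi}.$$

The Ricci curvature of $g$ is then $H_\varphi-g\ge-g$. We denote by $|\cdot|_g$ the norm on forms, normalized so that the $d\bar z_j$ are orthonormal when $g=I$. The volume is $dV=e^{\psi-\varphi}d\mathcal L$, and the metric balls are $B_g(x,r)$. The operator $\Delta_g=\sum g^{j\bar k}\partial_j\bar\partial_k$ is one quarter of the Laplace–Beltrami operator, and $P_t:=e^{t\Delta_g}$.

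We use two existence theorems.

**(K1)** If $\varphi=0$, every bounded pseudoconvex domain $U$ has a unique Kähler–Einstein potential $\psi_U$ [CY, MY]. By Yau's Schwarz lemmas [Y2, MY], $g\ge cI$ for some $c>0$, and $\psi_U\le\psi_{U'}$ on $U'$ whenever $U'\subseteq U$. Comparison with balls gives $-C_U\le\psi_U\le C_U+2n\log(1/\delta)$, where $\delta$ is the distance from $\partial U$.

**(K2)** If $U$ is smooth and strictly pseudoconvex and $\varphi\in C^\infty(\overline U)$ is psh, there is a potential $\psi$ that is bounded below and satisfies $g\ge cI$ for some $c>0$. This is [CY, Theorem 4.4], applied to the reference potential $-(n+1)\log(-\rho)$, where $\rho$ is a strictly psh defining function.

Completeness and the Ricci bound have the following standard consequences.

**(R1)** (Bishop–Gromov.) We have $V(B_g(x,1))\lesssim V(B_g(x,1/2))$. There is $b=b(n)\ge1$ such that $\int_Ue^{-b\,d_g(x,\cdot)}dV\lesssim V(B_g(x,1))$.

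**(R2)** (Li–Yau [LY].) A positive solution of $\partial_tw=\Delta_gw$ on $U\times(0,\infty)$ satisfies $|\bar\partial\log w|_g^2\lesssim1+|\partial_t\log w|$ at $t=1$. It also satisfies $w(y,1)\lesssim w(y',2)$ when $d_g(y,y')\le2$.

**(R3)** (Mean value inequality [LT].) If $w\ge0$ is smooth and $\Delta_gw\ge-Kw$ on $B_g(x,3)$, then
$$\sup_{B_g(x,1)}w\le \frac{C(n,K)}{V(B_g(x,1))}\int_{B_g(x,3)}w\,dV.$$

**(R4)** Bounded continuous subsolutions of the heat equation on $U\times[0,1]$ are bounded above by the supremum of their initial values [Do]. If $w\in C^2(U)$ is bounded above, there are points $x_i$ with $w(x_i)\to\sup w$ and $\limsup\Delta_gw(x_i)\le0$ [Y1].

**Lemma 1.2.** *In the situation of (K2), with $\varphi=t|z|^2$ and $t>0$, every $(0,1)$-form satisfies $|f|_g\le t^{-1/2}|f|$.*

*Proof.* Let $\eta$ be a constant $(1,0)$-form of Euclidean norm $1$, and let $Y$ be its $g$-dual vector. Then $|\eta|_g^2=\eta(Y)\le|Y|$. Bochner's formula gives
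$$\Delta_g\log|\eta|_g^2\ge\frac{\mathrm{Ric}(Y,\overline Y)}{|\eta|_g^2}=-1+\frac{t|Y|^2}{|\eta|_g^2}\ge-1+t|\eta|_g^2 .$$
Since $|\eta|_g$ is bounded, (R4) yields $t|\eta|_g^2\le1$. ∎

## 1.2 The Kohn Laplacian as a matrix Schrödinger operator

Until the end of the chapter, $\psi$ is a Kähler–Einstein potential for $(U,\varphi)$. We regard functions and forms as taking values in the trivial line bundle with metric $e^{-2\psi}$. Put $|\alpha|_*:=|\alpha|_ge^{-\psi}$, and let $\|\alpha\|_p$ be the $L^p(dV)$ norm of $|\alpha|_*$. Thus
$$\|\alpha\|_1=\int_U|\alpha|_g\,e^{-\varphi}d\mathcal L .$$

Let $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$, and let $\nabla_g$ be the Chern connection. For a line bundle with curvature $\Theta$, the Bochner–Kodaira formula reads
$$\Box=\tfrac14\nabla_g^*\nabla_g+W.$$
Here $W=-\frac12\operatorname{tr}\Theta$ on functions and $W=\Theta-\frac12\operatorname{tr}\Theta+\frac12\mathrm{Ric}$ on $(0,1)$-forms. For the Euclidean metric this is the matrix potential of [D, Section 2.8].

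In our case $\Theta=2g$. So $W=-n$ on functions, and $W=\frac32-n+\frac12g^{-1}H_\varphi$ on $(0,1)$-forms. In both degrees $W\ge-n$.

By completeness, $\Box$ is essentially self-adjoint on test forms and $e^{-t\Box}$ commutes with $\bar\partial$. The diamagnetic inequality for semigroups [Gü, Chapter VII] gives
$$|e^{-t\Box}\alpha|_*\le e^{nt}P_t|\alpha|_*.\tag{1.1}$$

**Lemma 1.3.** *Let $f$ be a $\bar\partial$-closed $(0,1)$-form with $\|f\|_1,\|f\|_2<\infty$. Then $f=\bar\partial u_1+f_1$, where $\|u_1\|_1\lesssim\|f\|_1$, $\bar\partial f_1=0$, and $|f_1|_*\le e^nP_1|f|_*$.*

The proof uses Bernstein's method for gradient bounds, in the form familiar from Bakry's work on semigroups.

*Proof.* Put $f_1:=e^{-\Box}f$ and $u_1:=\int_0^1\bar\partial^*e^{-t\Box}f\,dt$. The integral converges in $L^2$ by the spectral theorem. Since $e^{-t\Box}f$ is closed, $\bar\partial u_1=f-f_1$. The bound on $f_1$ is (1.1).

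Let $w$ be a test function and $w_t:=e^{-t\Box}w$. Both $\alpha=w_t$ and $\alpha=\bar\partial w_t$ solve the heat equation of $\Box$, so
$$(\partial_t-\Delta_g)|\alpha|_*^2\le-\tfrac12|\nabla_g\alpha|_*^2+2n|\alpha|_*^2.$$
Also $|\nabla_gw_t|_*^2\ge2|\bar\partial w_t|_*^2$. Therefore $e^{-2nt}(|w_t|_*^2+t|\bar\partial w_t|_*^2)$ is a subsolution of the heat equation. It is bounded for $t\le1$ by (1.1), and (R4) gives
$$\|\bar\partial w_t\|_\infty\le e^nt^{-1/2}\|w\|_\infty\qquad(0<t\le1).$$
By duality $\|\bar\partial^*e^{-t\Box}f\|_1\le e^nt^{-1/2}\|f\|_1$. Integrating in $t$ finishes the proof. ∎

## 1.3 First intermezzo: an Agmon-type estimate

Let $U'\subseteq U$ be a pseudoconvex domain and let $\Phi=k\psi+\phi$, where $k>0$ and $\phi$ is psh on $U'$. We recall Hörmander's theorem in Demailly's form [Dem]. If $f$ is a closed $(0,1)$-form and the right-hand side below is finite, then $\bar\partial u=f$ has a solution with
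$$\int_{U'}|u|^2e^{-\Phi}d\mathcal L\le\frac1k\int_{U'}|f|_g^2e^{-\Phi}d\mathcal L.\tag{1.2}$$

As in [Del] and [D], coercivity allows us to insert an exponential weight. The short proof below is that of Berndtsson and Charpentier [BeC].

**Lemma 1.4.** *If $a$ is a bounded, real, locally Lipschitz function with $|\bar\partial a|_g\le\sqrt k$, there is a solution with*
$$\int_{U'}|u|^2e^{a-\Phi}d\mathcal L\le\frac4k\int_{U'}|f|_g^2e^{a-\Phi}d\mathcal L.$$

*Proof.* Let $u$ be the minimal solution in $L^2(e^{a/2-\Phi})$. Then $ue^{a/2}$ is orthogonal to holomorphic functions in $L^2(e^{-\Phi})$, so it obeys (1.2) with datum $(f+\frac12u\bar\partial a)e^{a/2}$. In the norm of $L^2(e^{a-\Phi})$ this gives $\|u\|\le k^{-1/2}\|f\|+\frac12\|u\|$. ∎

## 1.4 Peak weights

**Proposition 1.5.** *There is $\lambda=\lambda(n)\in(0,1)$ with the following property. For every $x\in U$ there is a function $\gamma$ such that $\psi+\gamma$ is psh on $U$, $\gamma\ge0$ almost everywhere on $B_g(x,1)$, and*
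$$\int_Ue^{\lambda\gamma}dV\lesssim V(B_g(x,1)).$$

It is essential that $\lambda<1$, since the remaining curvature $(1-\lambda)g$ will be used in (1.2). We start from a large exponent and lower it in steps. At exponent $1+k$, Lemma 1.4 gains decay of rate $\sqrt k$. This is much larger than $k$ when $k$ is small, so the process crosses the value $1$.

Fix $x$, and write $B:=B_g(x,1)$ and $\varrho:=d_g(x,\cdot)$. With $b$ as in (R1), put
$$\beta:=\frac{2b^2}{2b^2+1},\qquad\lambda_j:=\beta^{-j}\Big(1+\frac1{4b^2}\Big)\quad(j\ge-1).$$
Then $\lambda_{-1}<1<\lambda_0$. Let $J$ be the first index with $\lambda_J\ge1+4b^2$.

We also fix a pseudoconvex domain $U'\Subset U$ containing the closure of $B_g(x,3)$, and a probability measure $\nu$ on $\overline B$. No implicit constant will depend on these choices.

By Bremermann's theorem [Br], $\psi$ is a uniform limit on $\overline{U'}$ of finite maxima of functions $c^{-1}\log|h|$, with $h$ holomorphic on $U$ and $c\in\mathbb N$. Taking powers, we find $h_1,\dots,h_N$ and an integer $m\ge\max\{\lambda_J,4\log N\}$ such that
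$$\Big|\frac1m\log\max_i|h_i|^2-\psi\Big|\le\frac12\quad\text{on }\overline{U'}.$$
For $\sigma\not\equiv0$ holomorphic on $U'$, put $\gamma_\sigma:=\frac1m\log|\sigma|^2-\psi$. For $0<\lambda\le\lambda_J$ and $\kappa\in\mathbb R$, define
$$L(\lambda,\kappa):=\inf_\sigma\left\{\log\Big(\frac1{V(B)}\int_{U'}e^{\lambda\gamma_\sigma+\kappa\varrho}dV\Big)-\lambda\int\gamma_\sigma\,d\nu\right\}.$$
The expression in braces is unchanged if $\sigma$ is multiplied by a constant. Since $\varrho$ is non-negative and bounded on $U'$, the function $L$ is non-decreasing and continuous in $\kappa$.

We record two bounds:
$$L(\lambda_J,-b)\le C,\qquad L(\lambda,\kappa)\ge-C\quad(|\kappa|\le\lambda_J).\tag{1.3}$$

For the first, take $\sigma=\sum_ie^{\sqrt{-1}\vartheta_i}h_i$. Then $\gamma_\sigma\le1$ on $U'$. By Jensen's formula, the average of $\log|\sigma|$ over the phases is at least $\log\max|h_i|$. Hence $\int\gamma_\sigma d\nu\ge-1$ for some choice of the phases, and (R1) applies.

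For the second, observe that $w=(|\sigma|^2+\varepsilon)^{\lambda/m}e^{-\lambda\psi}$ satisfies $\Delta_gw\ge-n\lambda w$. Apply (R3) and let $\varepsilon\to0$.

**Lemma 1.6.** *Let $1<\lambda\le\lambda_J$ and $k:=\lambda-1$. Then $\kappa\mapsto L(\lambda,\kappa)-2\kappa^2/k$ is concave on $[-\sqrt k,\sqrt k]$.*

This is an analogue of Berndtsson's convexity theorem for Bergman kernels [Be2]. The use of an extremal function as its own weight is taken from Berndtsson and Păun [BP].

*Proof.* Put $r:=2\lambda/m\le2$, so that
$$e^{\lambda\gamma_\sigma}dV=|\sigma|^re^{-k\psi-\varphi}d\mathcal L.$$
Fix $|\kappa|<\sqrt k$, and drop $\lambda$ from the notation.

The infimum $L(\kappa)$ is attained. Indeed, a minimizing sequence normalized in $L^r$ is a normal family. Fatou's lemma applies to the first integral, and its reverse form applies to the second, which also shows that the limit is not zero. Let $\sigma$ be a minimizer, and let $\mu$ be the probability measure proportional to $e^{\lambda\gamma_\sigma+\kappa\varrho}dV$ on $U'$.

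Apply Lemma 1.4 with $\phi=\varphi+(2-r)\log|\sigma|$, $a=\kappa\varrho$ and $f=\sigma\bar\partial\varrho$. Since $|\bar\partial\varrho|_g\le1$, we get a solution $u$ for which $q:=u/\sigma$ satisfies
$$\int|q|^2d\mu\le4/k.$$
The function $\tau:=u-\varrho\sigma$ is holomorphic. Using $\sigma_\zeta:=\sigma+\zeta\tau/r$ as a competitor, for small $\zeta\in\mathbb C$, we find
$$L(\kappa+\operatorname{Re}\zeta)-L(\kappa)\le\log\int\Big|1+\frac{\zeta(q-\varrho)}r\Big|^re^{\varrho\operatorname{Re}\zeta}d\mu-r\int\log\Big|\frac{\sigma_\zeta}\sigma\Big|\,d\nu.$$

Average over the circle $|\zeta|=s$. The last integral has non-negative average, by Jensen's formula. Let $M_s$ be the circle average of the integrand of the first integral. By concavity of the logarithm,
$$\frac1{2\pi}\int_0^{2\pi}L(\kappa+s\cos\vartheta)\,d\vartheta-L(\kappa)\le\int(M_s-1)\,d\mu.\tag{1.4}$$

At a point where $\sigma\ne0$, and for small $\zeta$, that integrand is the squared modulus of a holomorphic function $1+\zeta q/2+O(\zeta^2)$. Hence $(M_s-1)/s^2\to|q|^2/4$ as $s\to0$. Moreover
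$$0\le M_s-1\le C's^2(1+|q|^2)\qquad(s\le1),$$
where $C'$ depends on $r$ and $\sup_{U'}\varrho$. The left inequality is subharmonicity. For the right one, apply $y^{r/2}\le1+\frac r2(y-1)$ to $y=|(1+\zeta(q-\varrho)/r)e^{\zeta\varrho/r}|^2$, and use Parseval's identity.

By dominated convergence, the left side of (1.4) is at most $(1/k+o(1))s^2$.

Suppose that $L(\kappa)-(2/k+\varepsilon)\kappa^2$ were not concave for some $\varepsilon>0$. After adding an affine function it would have an interior local minimum. At that point the left side of (1.4) would be at least $(1/k+\varepsilon/2)s^2$, a contradiction. ∎

## 1.5 Proof of Proposition 1.5

Let $0\le j\le J$ and $k:=\lambda_j-1$. Suppose that $L(\lambda_j,\kappa_0)\le C$ for some $\kappa_0\in[-\sqrt k/2,0]$. By (1.3), this is true for $j=J$, with $\kappa_0=-b$.

Lemma 1.6 and the lower bound (1.3) at $-\sqrt k$ give $L(\lambda_j,\sqrt k)\le C$, with a new constant. Since $1/(2b)\le\sqrt k$, also $L(\lambda_j,1/(2b))\le C$. Now
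$$e^{\lambda_{j-1}\gamma_\sigma}=\big(e^{\lambda_j\gamma_\sigma+\varrho/(2b)}\big)^\beta\big(e^{-b\varrho}\big)^{1-\beta}.$$
Hölder's inequality and (R1) give $L(\lambda_{j-1},0)\le C$. After $J+1$ steps we have $L(\lambda,0)\le C$ for $\lambda:=\lambda_{-1}<1$.

Let $\mathcal K$ be the convex set of continuous functions $\gamma$ on $U'$ such that $\psi+\gamma$ is psh and $\int_{U'}e^{\lambda\gamma}dV\le C_1V(B)$. If $C_1=C_1(n)$ is large, then for every $\nu$ there is $\gamma\in\mathcal K$ with $\int\gamma\,d\nu\ge0$. Indeed, normalize an almost minimizing $\sigma$ by $\int\gamma_\sigma d\nu=0$, and take $\gamma=\max\{\gamma_\sigma,-M\}$ with $M$ large.

It follows that some $\gamma\in\mathcal K$ satisfies $\gamma>-1$ on $\overline B$. Otherwise we could separate the restrictions of $\mathcal K$ from the open convex set $\{w\in C(\overline B):w>-1\}$. The separating functional would be positive, giving a probability measure $\nu$ with $\int\gamma\,d\nu\le-1$ for all $\gamma\in\mathcal K$.

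Finally, add $1$ to $\gamma$ and let $U'$ exhaust $U$. The functions $e^{\lambda(\psi+\gamma)}$ are psh and bounded in $L^1_{\rm loc}$, hence locally uniformly bounded. Also $\psi+\gamma\ge\psi$ on $B$. A subsequence of the functions $\psi+\gamma$ therefore converges almost everywhere to a psh function, and Fatou's lemma concludes the proof. ∎

## 1.6 An $L^1$ estimate for $\bar\partial$

**Proposition 1.7.** *If $f$ is a $\bar\partial$-closed $(0,1)$-form with $\|f\|_1,\|f\|_2<\infty$, then $\bar\partial u=f$ has a solution with*
$$\int_U|u|e^{-\varphi}d\mathcal L\lesssim\int_U|f|_g\,e^{-\varphi}d\mathcal L.$$

In the situations (K1) and (K2), both norms are finite for every form with bounded coefficients. In one variable, estimates of this kind go back to Fornæss and Sibony [FS] and to Berndtsson [Be1].

*Proof.* By Lemma 1.3 it suffices to solve $\bar\partial u=f_1$, and we may assume $f_1\not\equiv0$. Choose points $x_j$ such that the balls $B_j:=B_g(x_j,1)$ cover $U$ and the balls $B_g(x_j,1/2)$ are disjoint. Put $c_j:=\sup_{B_j}|f_1|_*$. By (R1) and (R2),
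$$\sum_jc_jV(B_j)\lesssim\sum_j\int_{B_g(x_j,1/2)}P_2|f|_*\,dV\le\|f\|_1.$$

Let $\gamma_j$ be given by Proposition 1.5 at $x_j$, and put $G:=\sum_jc_je^{\lambda\gamma_j}$. Then $G\ge|f_1|_*$ almost everywhere, and $\int G\,dV\lesssim\|f\|_1$. The function $e^{\lambda\psi}G$ is a locally integrable sum of functions with psh logarithms. Hence $\lambda\psi+\log G$ agrees almost everywhere with a psh function.

Apply (1.2) with $k=1-\lambda$ and $\Phi=\psi+\varphi+\log G$. We obtain a solution with
$$\int\frac{|u|_*^2}G\,dV\le\frac1{1-\lambda}\int\frac{|f_1|_*^2}G\,dV\le\frac1{1-\lambda}\int G\,dV .$$
The Cauchy–Schwarz inequality gives $\|u\|_1\lesssim\int G\,dV\lesssim\|f\|_1$. ∎

# Chapter 2. A sufficient condition on every pseudoconvex domain

Section 2.1 states the result. Sections 2.2 through 2.4 prove it for starlike domains. Section 2.5 contains the estimate needed to patch local solutions, and Section 2.6 completes the proof. Implicit constants may depend on the domain and on $A$.

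## 2.1 The logarithmic Blaschke condition

**Theorem 2.1.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain with $C^2$ boundary, and let $A>3$. If $v$ is psh on $\Omega$ and*
$$\int_\Omega\delta\,\ell(\delta)^A\,\Delta v<\infty,$$
*then $v-\operatorname{Re}H\in W^{1,1}(\Omega)$ for some holomorphic function $H$ on $\Omega$.*

*In particular, every principal effective divisor $Z$ with $\mathcal B_A(Z)<\infty$ is the divisor of a function in $N(\Omega)$.*

The second statement follows from the first. If $h$ defines $Z$, take $v=\log|h|$, so that $\Delta v$ is a constant multiple of the area measure of $Z$. The trace theorem bounds the integrals of $\big|\log|he^{-H}|\big|$ over the surfaces $\{\delta=\varepsilon\}$. Recall that every divisor is principal when $H^2(\Omega,\mathbb Z)=0$.

## 2.2 A substitute for the boundary distance

In Sections 2.2 through 2.4, $U$ is a bounded pseudoconvex domain that is starlike with respect to every point of a closed ball $\{|y|\le a\}\subset U$. Such a domain is Lipschitz. We write $\delta$ for the distance from $\partial U$.

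Let $\psi=\psi_U$ be as in (K1), and add a constant to obtain a function $\Psi$ with $1\le\Psi\lesssim\ell(\delta)$. We have no control on the derivatives of $\log\delta$ in the metric $g$. In place of $1/\delta$ we therefore use
$$\Lambda(z):=2n+z\cdot\nabla\psi(z).$$

**Lemma 2.2.** *We have $\Lambda\gtrsim1/\delta$ and*
$$\Delta_g\Lambda=\Lambda,\qquad|\bar\partial\Lambda|_g\lesssim\Lambda,\qquad\Delta_g\Psi=n,\qquad|\bar\partial\Psi|_g\lesssim\Psi.$$

*Proof.* The identity $\Delta_g\Psi=n$ holds by definition. The bound on $\bar\partial\Psi$ is (R2) applied to $\Psi+nt$.

For $|y|\le a$ and $0<s\le1$, the map $z\mapsto y+s(z-y)$ sends $U$ into itself. The function
$$\psi_s(z):=\psi(y+s(z-y))+2n\log s$$
solves $\det H_{\psi_s}=e^{\psi_s}$, and $\psi_s\le\psi$ by the monotonicity in (K1). Differentiating at $s=1$, we see that $\Lambda_y:=\Lambda-y\cdot\nabla\psi$ is non-negative and satisfies $\Delta_g\Lambda_y=\Lambda_y$. Since $\Lambda_y(y)=2n$, it is positive by the strong maximum principle. Now (R2), applied to $e^t\Lambda_y$, gives $|\bar\partial\Lambda_y|_g\lesssim\Lambda_y$. Taking $y=0$ proves the two middle assertions.

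Since $\Lambda_y+\Lambda_{-y}=2\Lambda$, we also get $|\bar\partial(y\cdot\nabla\psi)|_g\lesssim\Lambda$. Thus
$$g_{j\bar j}=|\bar\partial\partial_j\psi|_g^2\lesssim\Lambda^2,$$
that is, $g\lesssim\Lambda^2I$. Consequently $|\nabla\Lambda|\lesssim\Lambda^2$, and $1/\Lambda$ has bounded Euclidean gradient.

The segment from $z$ to a nearest boundary point has infinite $g$-length, so $\Lambda$ is unbounded on it. Hence $1/\Lambda(z)\lesssim\delta(z)$. ∎

## 2.3 A Malliavin-type inequality

The Blaschke condition controls the Euclidean trace of $H_v$, while Proposition 1.7 requires its trace with respect to $g$. On strictly pseudoconvex domains this gap is filled by Malliavin's estimate [Ma]. The next lemma is our replacement for it.

**Lemma 2.3.** *If $A>3$ and $v$ is smooth and psh on $U$, then*
$$\int_U(\Delta_gv)\,\Lambda\Psi^{-A}\,d\mathcal L\lesssim\|v\|_{W^{1,1}(U)}.$$

*Proof.* Put $w:=\Lambda\Psi^{-A}e^{-\psi}$, so that $w\,dV=\Lambda\Psi^{-A}d\mathcal L$. By Lemma 2.2,
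$$|\bar\partial w|_g\lesssim\Psi w,\qquad|\Delta_gw|\lesssim\Psi^2w.$$
Let $\chi\in C_c^\infty(\mathbb R,[0,1])$ equal $1$ near $0$. By the same lemma, $\chi_R:=\chi(\Lambda/R)$ has compact support, and $|\bar\partial\chi_R|_g+|\Delta_g\chi_R|\lesssim1$. Thus
$$\int(\Delta_gv)\chi_Rw\,dV=\int v\,\Delta_g(\chi_Rw)\,dV\lesssim\int_U|v|\,\Lambda\Psi^{2-A}d\mathcal L.$$
Since $\Delta_gv\ge0$, Fatou's lemma allows us to let $R\to\infty$.

To bound the last integral, write
$$\Lambda\Psi^{2-A}=2n\Psi^{2-A}-\frac1{A-3}\,z\cdot\nabla\Psi^{3-A}.$$
The first term is bounded. For the second we use polar coordinates. Along a radial segment $0\le s\le r$ contained in $U$, integration by parts produces a non-positive boundary term, and $\Psi^{3-A}\le1$. So
$$-\int_0^r|v|\,s^{2n}\,\partial_s\Psi^{3-A}\,ds\le\int_0^r\big(2n|v|+s|\nabla v|\big)s^{2n-1}ds.$$
Let $r$ increase to the boundary and integrate over the directions. ∎

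## 2.4 Starlike domains

**Proposition 2.4.** *Let $A>3$, let $v$ be psh on $U$, and suppose that $\mathcal M:=\int_U\delta\ell(\delta)^A\Delta v$ is finite. There is a holomorphic $H$ with $\|v-\operatorname{Re}H\|_{W^{1,1}(U)}\lesssim\mathcal M$.*

*Proof.* Assume first that $v$ is smooth and psh near $\overline U$. Then
$$\mathcal D:=\inf_H\|v-\operatorname{Re}H\|_{W^{1,1}(U)}$$
is finite. Adding a pluriharmonic function does not change $\Delta_gv$, so the integral in Lemma 2.3 is $\lesssim\mathcal D$.

Put $f_j:=\bar\partial\partial_jv$. Since $H_v\ge0$, we have $|f_j|_g^2\le v_{j\bar j}\,\Delta_gv$. Also $\Lambda^{-1}\Psi^A\lesssim\delta\ell(\delta)^A$. Hence
$$\int_U|f_j|_g\,d\mathcal L\le\Big(\int_Uv_{j\bar j}\Lambda^{-1}\Psi^A\Big)^{1/2}\Big(\int_U(\Delta_gv)\Lambda\Psi^{-A}\Big)^{1/2}\lesssim\sqrt{\mathcal M\mathcal D}.$$
By Proposition 1.7, $\partial_jv=F_j+\eta_j$, where $\eta_j$ is holomorphic and $\|F_j\|_{L^1}\lesssim\sqrt{\mathcal M\mathcal D}$.

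The form $\sum\eta_jdz_j$ need not be closed, so we correct it. The functions
$$\eta_{jk}:=\partial_k\eta_j-\partial_j\eta_k=\partial_jF_k-\partial_kF_j$$
are holomorphic. Averaging against a radial test function and integrating by parts gives
$$|\eta_{jk}(z)|\lesssim\delta(z)^{-2n-1}\int_{B(z,\delta(z)/2)}|F|.\tag{2.1}$$
In particular $\int_U\delta|\eta_{jk}|\lesssim\|F\|_{L^1}$.

Define $H(z):=\int_0^1\sum_jz_j\eta_j(sz)\,ds$. Then
$$\partial_kH(z)-\eta_k(z)=\int_0^1s\sum_jz_j\eta_{jk}(sz)\,ds.$$
Note that $\delta\ge a(1-s)$ on $sU$. Using (2.1) for $s\le1/2$ and Fubini's theorem for $s\ge1/2$, we see that the right-hand side has $L^1$ norm $\lesssim\|F\|_{L^1}$.

Thus $\|\nabla(v-2\operatorname{Re}H)\|_{L^1}\lesssim\sqrt{\mathcal M\mathcal D}$. The Poincaré inequality gives $\mathcal D\lesssim\sqrt{\mathcal M\mathcal D}$, and so $\mathcal D\lesssim\mathcal M$.

For general $v$ and $1/2<s<1$, mollify $v$ at scale $a(1-s)/4$ and evaluate the result at $sz$. This gives a function $v_s$ that is smooth and psh near $\overline U$. Since $\delta(sz)\ge\max\{s\delta(z),a(1-s)\}$, we have $\int_U\delta\ell(\delta)^A\Delta v_s\lesssim\mathcal M$.

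Choose $H_s$ for $v_s$, with $\operatorname{Im}H_s(0)=0$. As $s\to1$ we have $v_s\to v$ in $W^{1,1}_{\rm loc}$, so the $H_s$ form a normal family. Any limit $H$ satisfies the required bound. ∎

## 2.5 Second intermezzo: solving $\bar\partial$ in $W^{1,1}$

In the rest of the chapter $\Omega$ is as in Theorem 2.1, and $\delta$ is again the distance from $\partial\Omega$.

**Lemma 2.5.** *Let $f$ be a $\bar\partial$-closed $(0,1)$-form, smooth in $\Omega$, with $\int_\Omega\delta|\nabla^2f|<\infty$. Then $\bar\partial u=f$ has a solution in $W^{1,1}(\Omega)$.*

We extend a solution towards the boundary one layer at a time. Following Kohn [K], we use the weight $t|z|^2$, with $t$ large, to make the corrections small.

*Proof.* Smoothing and cutting off the inner normal, we obtain a vector field $X\in C_c^\infty(\mathbb C^n,\mathbb C^n)$ and $s_0>0$ with the following properties. For $z\in\Omega$ and $0\le s\le s_0$, the point $z+sX(z)$ lies in $\Omega$, and
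$$\delta(z+sX(z))\ge\delta(z),\qquad\delta(z+sX(z))>s/2.$$
Moreover, the maps $z\mapsto z+sX(z)$ are diffeomorphisms with Jacobian between $1/2$ and $2$.

Let $K\ge2$ and $t\ge1$ be parameters, and put
$$r_k:=K^{-k}\min\{1/t,s_0/8\},\qquad[w]_r:=\int_{\{\delta>r\}}|w|\,e^{-t|z|^2}d\mathcal L.$$
Displacements of size $O(r_0)$ change the weight by a bounded factor. So the constants below are independent of $K$, $t$ and $k$ until the parameters are chosen.

We construct smooth solutions $u_k$ on $\{\delta>r_k\}$, starting from an arbitrary solution $u_0$. Write
$$Y_k:=[\nabla^2u_k]_{2r_k},\qquad Q_k:=[\nabla^2f]_{r_k/2}.$$
By hypothesis, $\sum r_kQ_k<\infty$.

*Extrapolation.* Given $u_k$, let $\varepsilon:=4r_k$ and
$$Ew(z):=2w(z+\varepsilon X(z))-w(z+2\varepsilon X(z)).$$
The function $Eu_k$ is smooth on all of $\Omega$. Taylor's formula gives $[Ew-w]_r\lesssim\varepsilon^2[\nabla^2w]_r$ for every $r$. By the chain rule,
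$$\nabla Eu_k=E\nabla u_k+2\varepsilon(DX)^T\big(\nabla u_k(z+\varepsilon X)-\nabla u_k(z+2\varepsilon X)\big).$$
The last term has norm $[\,\cdot\,]_0\lesssim\varepsilon^2Y_k$. Differentiating once more gives $[\nabla^2Eu_k]_0\lesssim Y_k$. Hence the closed form $e_k:=f-\bar\partial Eu_k$ satisfies
$$[e_k]_{r_{k+1}/2}\lesssim r_k^2(Y_k+Q_{k+1}).$$

*Correction.* Since $-\log\delta$ is psh, there is a smooth strictly pseudoconvex open set between $\{\delta>r_{k+1}\}$ and $\{\delta>r_{k+1}/2\}$. Apply Proposition 1.7 and Lemma 1.2 on its components. We get a smooth solution of $\bar\partial w_k=e_k$ with
$$[w_k]_{r_{k+1}}\lesssim t^{-1/2}r_k^2(Y_k+Q_{k+1}).$$
Put $u_{k+1}:=Eu_k+w_k$.

*The recursion.* Truncating the Bochner–Martinelli kernel gives the identity $u=\phi_r*u+\Gamma_r*\bar\partial u$. Here the kernels are supported in $B(0,r)$, the kernel $\phi_r$ is a rescaled test function, and $\|\Gamma_r\|_{L^1}\lesssim r$. With $r=r_{k+1}$, on $\{\delta>2r\}$ we have
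$$\nabla^2u_{k+1}=\phi_r*\nabla^2Eu_k+(\nabla^2\phi_r)*w_k+\Gamma_r*\nabla^2f.$$
Therefore, for some $C_1\ge1$,
$$Y_{k+1}\le C_1(1+K^2t^{-1/2})(Y_k+Q_{k+1}).$$
Choose $K=4C_1$ and $t=K^4$. Then $r_{k+1}Y_{k+1}\le\frac12r_k(Y_k+Q_{k+1})$. It follows that the numbers $a_k:=r_k(Y_k+Q_{k+1})$ are summable.

*Convergence.* The difference $u_{k+1}-u_k$ is holomorphic on $\{\delta>r_k\}$, and $[u_{k+1}-u_k]_{2r_k}\lesssim r_ka_k$. So $u_k$ converges locally uniformly to a solution $u$ on $\Omega$. Cauchy's estimates give
$$[\nabla^2u]_{3r_k}\lesssim Y_k+r_k^{-2}\sum_{l\ge k}r_la_l.$$
Multiplying by $r_k$ and summing, we obtain $\int_\Omega\delta|\nabla^2u|<\infty$. Integration along the normals (Hardy's inequality) gives $u\in W^{1,1}(\Omega)$. ∎

## 2.6 Proof of Theorem 2.1

If $B$ is a small enough ball centered at a point of $\overline\Omega$, then $\Omega\cap B$ is pseudoconvex and starlike with respect to a ball. For a boundary point this holds because $\partial\Omega\cap B$ is a graph of small slope. Cover $\overline\Omega$ by finitely many such balls $B_i$, and take a subordinate smooth partition of unity $\chi_i$.

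The boundary distance of $\Omega\cap B_i$ is at most $\delta$. So Proposition 2.4 provides holomorphic functions $H_i$ with
$$v-\operatorname{Re}H_i\in W^{1,1}(\Omega\cap B_i).$$

Put $f:=\bar\partial\sum_j\chi_jH_j$. Given a point of $\overline\Omega$, take a small ball $B'$ around it that is contained in $B_j$ whenever it meets $\operatorname{supp}\chi_j$. Fix one such index $i$. On $\Omega\cap B'$ we have
$$f=\sum_j(H_j-H_i)\bar\partial\chi_j.$$
The real parts of the functions $H_j-H_i$ belong to $W^{1,1}(\Omega\cap B')$. By the Cauchy–Riemann equations and the Poincaré inequality, so do the functions themselves. Cauchy's estimates then show that $\delta|\nabla^2f|$ is integrable on $\Omega\cap\frac12B'$, and hence on $\Omega$ by compactness.

Let $u$ be given by Lemma 2.5. Then $H:=\sum_j\chi_jH_j-u$ is holomorphic, and
$$v-\operatorname{Re}H=\sum_j\chi_j(v-\operatorname{Re}H_j)+\operatorname{Re}u\in W^{1,1}(\Omega).\qquad∎$$

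# Chapter 3. Model domains where the Blaschke condition is not sufficient

Section 3.1 states the counterexamples. Section 3.2 reduces them to a property of monomials, which is verified in Sections 3.3 and 3.4. Implicit constants depend only on the domain and, where it appears, on $A$.

## 3.1 The counterexamples

The domain $\Omega_n$ of the Introduction is a bounded complete Reinhardt domain. Its defining function is psh and has positive radial derivative on the boundary. So $\Omega_n$ is pseudoconvex with smooth real-algebraic boundary, and hence of finite type [DF]. It is contractible, so there is no topological obstruction.

For $i\ge1$, put
$$k_i:=2^{2^i},\qquad\xi_i(z):=i\,4^{-i}k_i^{\,n-2}\,z_2^2z_n^{k_i}.\tag{3.1}$$

**Theorem 3.1.**

*(i) For $n\ge3$, the set*
$$Z:=\bigcup_{i\ge1}\big\{z\in\Omega_n:\ \xi_i(z)\in\{-1,-2,-3,\dots\}\big\}$$
*is a hypersurface with $\mathcal B_A(Z)<\infty$ for every $A<1$. It is contained in the divisor of a non-zero function in $N(\Omega_n)$, but it is not the divisor of any function in $N(\Omega_n)$.*

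*(ii) There is a smoothly bounded pseudoconvex complete Reinhardt domain in $\mathbb C^2$ containing a hypersurface that satisfies the Blaschke condition and is not the divisor of a Nevanlinna function.*

The mechanism is Lindelöf's observation on entire functions of integer order (see [Le]). The function $\sin\pi\xi$ has exponential type, but no function of exponential type has exactly the negative integers as its zeros. The best one can do is the growth $|\xi|\log|\xi|$ of $1/\Gamma$. We transplant this extra logarithm to the domain by means of monomials whose $L^1$ mass is spread over many orders of magnitude.

## 3.2 A criterion in terms of monomials

Let $\Omega$ be a smoothly bounded complete Reinhardt domain with $r\overline\Omega\subset\Omega$ for $r<1$. Let $\omega$ be its harmonic measure at $0$. This measure is invariant under the torus and comparable to surface measure.

**Lemma 3.2.** *Let $\xi_i=T_iz^{\alpha_i}$ be monomials, with $T_i>0$ and with pairwise linearly independent exponents $\alpha_i$. Assume that*
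$$\sum_i\int|\xi_i|\,d\omega<\infty,\qquad\lim_{i\to\infty}\ \inf_{c\in\mathbb R}\int|\xi_i|\,\big|\log^+|\xi_i|-c\big|\,d\omega=\infty.\tag{3.2}$$
*Then $Z:=\bigcup_i\{\xi_i\in\{-1,-2,\dots\}\}$ is a hypersurface in $\Omega$. It is contained in the divisor of a non-zero Nevanlinna function, and so satisfies the Blaschke condition. It is not the divisor of a Nevanlinna function.*

*Proof.* Each $|\xi_i|$ is bounded by its Poisson integral. Hence $\sum|\xi_i|$ converges locally uniformly and has a harmonic majorant. The product
$$h_0:=\prod_i\frac{\sin\pi\xi_i}{\pi\xi_i}$$
therefore converges, and $\log^+|h_0|\le\pi\sum|\xi_i|$. Thus $h_0\in N(\Omega)$, and $h_0$ vanishes on $Z$.

Let $\Pi(\xi):=\prod_{j\ge1}(1+\xi/j)e^{-\xi/j}$. The product $\prod_i\Pi(\xi_i)$ converges too. The sets $\{\xi_i=-j\}$ are smooth, and no two of them share a component, because the exponents are pairwise independent. So the divisor of this product is $Z$, with multiplicity one.

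Suppose that $h\in N(\Omega)$ has divisor $Z$. Then
$$h=e^H\prod_i\Pi(\xi_i)$$
with $H$ holomorphic. If $w$ is a harmonic majorant of $\log^+|h|$, then
$$\int\big|\log|h(rz)|\big|\,d\omega(z)\le2w(0)-\log|h(0)|\qquad(r<1).\tag{3.3}$$

We compute the Fourier coefficient of $\log|h|$ of frequency $\alpha_i$ on the torus orbit of a point $z$. There are three kinds of terms.

- The term $\operatorname{Re}H$ contributes $\frac12c_i\xi_i(z)$, for a constant $c_i\in\mathbb C$.
- A term $\log|\Pi(\xi_l)|$ with $l\ne i$ contributes nothing, since its frequencies are multiples of $\alpha_l$.
- For the term $\log|\Pi(\xi_i)|$ we use
$$\frac1{2\pi}\int_0^{2\pi}\log\Big|1+\frac{se^{\sqrt{-1}\vartheta}}j\Big|\,e^{-\sqrt{-1}\vartheta}d\vartheta=\frac12\min\Big\{\frac sj,\frac js\Big\}.$$
Its contribution is $-\frac12\xi_i(z)\,p(|\xi_i(z)|)$, where
$$p(s):=\sum_{1\le j<s}\Big(\frac1j-\frac j{s^2}\Big)=\log^+s+O(1).$$

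The modulus of a Fourier coefficient is at most the mean of $\big|\log|h|\big|$ on the orbit. Integrate this inequality over $r\partial\Omega$, use (3.3), and let $r\to1$. We find that
$$\int|\xi_i|\,\big|p(|\xi_i|)-c_i\big|\,d\omega$$
is bounded independently of $i$. Replacing $c_i$ by its real part and $p$ by $\log^+$, we contradict (3.2). ∎

## 3.3 Proof of part (i) of Theorem 3.1

Write $\Omega_n=\{|z_n|^2+P<1\}$, and put $x:=|z_1|^2$, $y:=|z_2|^2$ and $z':=(z_3,\dots,z_{n-1})$. Then
$$P=x^4+y^4+xy^2+|z'|^2.$$
On the part of the boundary where $P\le1/2$, the measure $\omega$ is comparable to $d\mathcal L(z_1,\dots,z_{n-1})\,d(\arg z_n)$. On the rest of the boundary $|z_n|^k\le2^{-k/2}$.

Fix $i$, and write $k=k_i$ and $T=i4^{-i}k^{n-2}$. The exponents in (3.1) are pairwise independent, so we only have to verify (3.2) and the weighted Blaschke condition.

**The mass of $\xi_i$.** On the boundary $|z_n|^k\le e^{-kP/2}$. Integrating first in $z'$ and $x$, we get
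$$\int|\xi_i|\,d\omega\lesssim T2^{-k/2}+Tk^{3-n}\int_0^\infty y\,\min\Big\{k^{-1/4},\frac1{ky^2}\Big\}e^{-ky^4/2}\,dy.$$
The two terms in the minimum agree at $y=k^{-3/8}$, and the last integral is $\lesssim k^{-1}\log k$. Since $\log k\approx2^i$,
$$\int|\xi_i|\,d\omega\lesssim i2^{-i}.\tag{3.4}$$
This is the first condition in (3.2).

**The spread of $\xi_i$.** Consider the part of the boundary where
$$k^{-3/8}\le y\le k^{-1/4},\qquad x\le\frac1{ky^2},\qquad|z'|^2\le\frac1k.$$
There $P\le4/k$, so for large $i$ we have $|z_n|^k\approx1$ and $|\xi_i|\approx Ty$. In particular $|\xi_i|\ge1$ for large $i$, and
$$\log^+|\xi_i|=\log T+\log y+O(1).$$
The image under $y$ of the measure $|\xi_i|\,d\omega$, restricted to this region, is comparable to
$$Ty\,k^{3-n}\,\frac{dy}{ky^2}=i4^{-i}\,\frac{dy}y.$$
The variable $\log y$ ranges over an interval $I$ of length $\frac18\log k\approx2^i$, and $\int_I|s-c|\,ds\ge|I|^2/4$ for every $c$. Hence, for large $i$,
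$$\inf_c\int|\xi_i|\,\big|\log^+|\xi_i|-c\big|\,d\omega\gtrsim i4^{-i}|I|^2\approx i.$$
This is the second condition in (3.2).

**The weighted Blaschke condition.** Since $|\xi_i|\le k^{n-2}$ in $\Omega_n$, the $i$-th part $Z_i$ of $Z$ is the divisor of the polynomial
$$p_i:=\prod_{1\le j\le k^{n-2}}(1+\xi_i/j).$$
The Green function with pole at $0$ is $\gtrsim\delta$. So the formulas of Green and Jensen give
$$\mathcal B_0(Z_i)\lesssim\int\log|p_i|\,d\omega=\int\sum_j\log^+\frac{|\xi_i|}j\,d\omega\le\int|\xi_i|\,d\omega.$$
Moreover $p_i$ has degree $\lesssim k^{n-1}$, so $Z_i$ has area $\lesssim k^{n-1}$. Splitting $Z_i$ at $\delta=k^{-n}$ and using (3.4), we obtain
$$\mathcal B_A(Z_i)\lesssim2^{iA}\big(i2^{-i}+k_i^{-1}\big).$$
This is summable for $A<1$, and part (i) follows from Lemma 3.2. ∎

## 3.4 Proof of part (ii) of Theorem 3.1

Let $\chi$ be a smooth convex function on $\mathbb R$ that equals $\max\{x,0\}$ for $|x|\ge1$. Then $\chi(x)\ge\max\{x,0\}$ everywhere. Put $\rho_i:=2^{-2^i}$, $m_i:=\rho_i^{-i}$, and
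$$Q(z_1):=\sum_{i\ge1}\frac3{m_i}\,\chi\Big(\log\frac{|z_1|}{\rho_i}\Big).$$
The derivatives of order $l\ge1$ of the $i$-th term are $O(m_i^{-1}\rho_i^{-l})$. So $Q$ is smooth, subharmonic and non-decreasing in $|z_1|$. Define
$$\Omega:=\big\{|z_2|^2e^{2Q(z_1)}+\chi(|z_1|^2-2)<1\big\}.$$
The defining function is psh and has positive radial derivative on the boundary. Thus $\Omega$ is a smoothly bounded pseudoconvex domain of the kind considered in Section 3.2. Over $s:=|z_1|\le1$ its boundary is $\{|z_2|=e^{-Q}\}$.

We apply Lemma 3.2 to
$$\xi_i:=i4^{-i}\rho_i^{-3}\,z_1z_2^{m_i}.$$
On $\overline\Omega$ we have $|z_2|^{m_i}\le e^{-m_iQ}\le\min\{1,(\rho_i/s)^3\}$. Hence
$$\int|\xi_i|\,d\omega\lesssim i4^{-i}\Big(1+\int_{\rho_i}^1\frac{ds}s\Big)\lesssim i2^{-i}.$$

Now let $e\rho_i\le s\le\rho_{i-1}/e$. The terms of $Q$ with index less than $i$ vanish there, and those with index greater than $i$ add up to $O(1/m_i)$. On this part of the boundary we therefore have
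$$|\xi_i|\approx i4^{-i}s^{-2},$$
which exceeds $1$ for large $i$. The image of $|\xi_i|\,d\omega$ under $s$ is comparable to $i4^{-i}ds/s$, and $\log s$ ranges over an interval of length $\approx2^i$. As in Section 3.3, the infimum in (3.2) is $\gtrsim i$. This completes the proof of Theorem 3.1. ∎
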